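\documentclass[twoside,12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\title{On Exotic Spheres and the\\ Real Loci of Rational Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{dfn}{Definition}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\K{\mathbb K}
\def\Af{\mathbb A}
\def\Diff{\mathrm{Diff}}
\def\re{\mathrm{Re}\,}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed 2-connected 7-manifold with cyclic third
homology group, and in particular every homotopy 7-sphere, is
diffeomorphic to the real locus of a smooth projective variety which is
rational over $\R$. The same holds for the 8128 homotopy 15-spheres that
bound parallelizable manifolds and for all Kervaire spheres. Each of
these varieties contains an affine open set which is a good
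complexification in the sense of Totaro. We also construct rational
varieties whose real loci are exotic spheres of dimensions 8, 10 and 16.
\end{abstract}

\section{Introduction}

By a {\it rational model} of a closed connected smooth manifold $M$ we
mean a smooth projective real variety, birational over $\R$ to a
projective space, whose real locus is diffeomorphic to $M$. Nash
\cite{Nash} asked whether every manifold can be realized by a rational
variety. For smooth projective varieties the answer is negative, by the
work of Comessatti in dimension 2, of Koll\'ar \cite{Kollar} in dimension
3 and of Viterbo and Eliashberg in higher dimensions (see
\cite{Mangolte}). The manifolds excluded by these results have nontrivial
fundamental groups. To my knowledge the question is open for simply
connected manifolds, and even for homotopy spheres.

There is a related problem for affine varieties. A {\it good
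complexification} of $M$ is a smooth affine real variety $X$ such that
$X(\R)$ is diffeomorphic to $M$ and $X(\R)\subset X(\C)$ is a homotopy
equivalence. Kulkarni \cite{Kulkarni} showed that its existence implies
$\chi(M)\geq0$. Totaro \cite{Totaro} constructed many examples and
suggested that the manifolds with a good complexification are those
which admit nonnegative sectional curvature. All homotopy 7-spheres
admit such metrics, by Grove and Ziller \cite{GZ} and Goette, Kerin and
Shankar \cite{GKS}. The constructions in these three papers rest on
actions of compact Lie groups.

In the first part we answer both existence questions, with one variety,
for all 2-connected 7-manifolds with cyclic $H_3$. There is no condition
on the linking form, the Pontrjagin class or the smooth structure. We do
the same for the group $bP_{16}$ and, up to connected sum with one fixed
homotopy sphere, for all 6-connected 15-manifolds with cyclic $H_7$
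(Theorem 2). The Kervaire spheres give exotic examples in infinitely many
dimensions (Theorem 3). Like the cohomogeneity one manifolds in the work
just cited, our manifolds are unions of two disc bundles, but the gluing
map may lie in any isotopy class in dimension 7. The second part gives
rational models of exotic spheres which bound no parallelizable manifold
(Theorem 4). As a result, the question of Nash has a positive answer for
all homotopy spheres of dimensions 7, 8 and 16. We do not settle it for
homotopy spheres of every dimension, and we do not decide the equivalence
suggested by Totaro.

\section{Rational good complexifications}

We first recall what is needed about diffeomorphisms of $S^3\times S^3$
and $S^7\times S^7$. In \S2.2 we glue two families of products of
quadrics over the affine line and determine the topology of the result.
The applications are in \S2.3 and \S2.4. All varieties are defined over
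$\R$. The letter $N$ denotes the sum of the squares of the coordinates of
a vector, also when they are complex. For a diffeomorphism $f$ of
$S^p\times S^q$ we put
$$M_f=D^{p+1}\times S^q\ \cup_f\ S^p\times D^{q+1},$$
where a boundary point $z$ of the first piece is identified with $f(z)$.

\subsection{Results of Kreck and Krylov}

Smooth maps $\alpha:S^p\to O(q+1)$ and $\beta:S^q\to O(p+1)$ define
diffeomorphisms
$$B_\alpha(x,y)=(x,\alpha(x)y),\qquad A_\beta(x,y)=(\beta(y)x,y)$$
of $S^p\times S^q$. Let $P(\alpha,\beta)$ be the plumbing of the disc
bundles over $S^{p+1}$ and $S^{q+1}$ with clutching functions $\alpha$
and $\beta$. Then (Milnor \cite{Milnor})
\begin{equation}\label{plumb}
\partial P(\alpha,\beta)\cong M_f\qquad\mbox{for }f=A_\beta^{-1}B_\alpha .
\end{equation}

Let $\K$ be the algebra of quaternions or of octonions, $d=\dim\K$ and
$m=d-1$. We regard $\K$ as an affine space and write $\K^\times$ for the
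open subvariety $N\neq0$, on which $x^{-1}=\bar x/N(x)$ is regular. The
norm $N$ is multiplicative, and any two elements generate an associative
subalgebra. Therefore the formulas
$$
\begin{array}{lll}
Y(x,y)=(x,xy),&U(x,y)=(y^{-1}x,y),&I(x,y)=(x^{-1},y),\\[2pt]
A(x,y)=(yxy^{-1},y),&B(x,y)=(x,xyx^{-1})&
\end{array}
$$
define automorphisms of the variety $\K^\times\times\K^\times$.

\begin{dfn}
$W$ is the group generated by $Y,U,I,A,B$.
\end{dfn}

Each $\Phi\in W$ has a matrix $L=(l_{ab})\in GL_2(\Z)$ such that
$\Phi(x,y)=(x',y')$ implies
\begin{equation}\label{norms}
N(x')=N(x)^{l_{11}}N(y)^{l_{12}},\qquad
N(y')=N(x)^{l_{21}}N(y)^{l_{22}}.
\end{equation}
If $x$ and $y$ are multiplied by positive real numbers, then so are $x'$
and $y'$. Both statements are clear for the generators and their
inverses. In particular, $W$ acts on $S^m\times S^m$.

Let $\Theta_n$ be the group of homotopy $n$-spheres and $bP_{n+1}$ the
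subgroup of those which bound parallelizable manifolds. Let $T$ be the
group of isotopy classes of diffeomorphisms of $S^m\times S^m$ that act
trivially on homology. Kreck \cite[Theorem 2]{Kreck} gives exact sequences
\begin{gather}
1\longrightarrow T\longrightarrow\pi_0\Diff^+(S^m\times S^m)
\longrightarrow SL_2(\Z)\longrightarrow1,\label{k1}\\
0\longrightarrow\Theta_{2m+1}\stackrel{\iota}{\longrightarrow}T
\stackrel{\chi}{\longrightarrow}
\mathrm{Hom}\big(H_m(S^m\times S^m),S\pi_m(SO(m))\big)\longrightarrow0.
\label{k2}
\end{gather}
Here $S\pi_m(SO(m))$ is the image of $\pi_m(SO(m))$ in $\pi_m(SO(m+1))$.
The map $\chi$ records the action of a diffeomorphism on the stabilized
normal bundle of an embedded $m$-sphere that it fixes pointwise. The
class $\iota(\Sigma)$ is supported in a disc, and for a suitable choice
of orientations
\begin{equation}\label{sum}
M_{\iota(\Sigma)f}\cong M_f\#\Sigma .
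\end{equation}
The group $\pi_m(SO(m))\cong\Z$ is generated by the conjugation
$\rho(x)y=xyx^{-1}$, which stabilizes to twice a generator of $\pi_m(SO)$
(see \cite{TSY} for $m=7$).

\begin{lem}
{\rm(a)} Every diffeomorphism of $S^3\times S^3$ is isotopic to an element
of $W$.

{\rm(b)} Every diffeomorphism of $S^7\times S^7$ is isotopic to
$\iota(\Sigma)\Phi$ for some $\Sigma\in\Theta_{15}$ and $\Phi\in W$. If
$\Sigma\in bP_{16}$, then the class $\iota(\Sigma)$ contains an element of
$W$.
\end{lem}

\begin{proof}
Since $I$ reverses the orientation, we need only consider orientation
preserving diffeomorphisms. Krylov \cite[Theorems 1--3]{Krylov} proved
that $\pi_0\Diff^+(S^3\times S^3)$ is generated by $Y,U,A,B$ together with
$\iota(\Theta_7)$, and that the commutator of $A$ and $B$ generates
$\iota(\Theta_7)$. This is (a).

For (b) we follow his argument. The images of $Y$ and $U$ generate
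$SL_2(\Z)$. The map $B$ fixes $S^7\times1$ and $1\times S^7$ pointwise. It
acts on the normal bundle of the first sphere by $\rho$ and on that of
the second trivially. For $A$ the two spheres are interchanged. Thus
$\chi(A)$ and $\chi(B)$ generate the last group of (\ref{k2}), and the
first assertion follows from (\ref{k1}) and (\ref{k2}).

The commutator $C=B^{-1}A^{-1}BA$ lies in the kernel of $\chi$, so it is
isotopic to $\iota(\Sigma_0)$, where $\Sigma_0\cong M_C$ by (\ref{sum}).
Now $A$ extends over $D^8\times S^7$ and $B$ extends over
$S^7\times D^8$. Hence
$$\Sigma_0\cong M_{A^{-1}B}\cong\partial P(\rho,\rho).$$
This sphere is known to generate $bP_{16}\cong\Z_{8128}$. Indeed, a
homotopy sphere which bounds a 7-connected 16-manifold lies in $bP_{16}$
by Wall \cite{Wall}. The manifold $P(\rho,\rho)$ has hyperbolic
intersection form, and $p_2$ takes the value $\pm12$ on each of its two
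core spheres. So the Eells--Kuiper invariant \cite{EK} of the boundary is
$$\frac{p_2^2-36\,\mathrm{sign}}{2^{11}\cdot3^2\cdot127}
=\pm\frac{288}{2^{11}\cdot3^2\cdot127}=\pm\frac1{8128}\in\mathbb Q/\Z.$$
The powers of $C$ therefore represent all of $\iota(bP_{16})$.
\end{proof}

\subsection{Gluing over the affine line}

The following lemma allows us to work with varieties that are not
complete.

\begin{lem}
Let $X$ be a smooth quasi-projective variety, rational over $\R$. If
$X(\R)$ is compact and connected, then $X$ is an open subset of a rational
model of $X(\R)$.
\end{lem}

\begin{proof}
By resolution of singularities \cite{Hironaka}, $X$ is a dense open subset
of a smooth projective variety $\bar X$. The real points of
$\bar X\setminus X$ form a set of dimension less than $\dim X$, so $X(\R)$
is dense in the manifold $\bar X(\R)$. Being compact, it is all of
$\bar X(\R)$.
\end{proof}

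Fix $p,q\geq1$ and integers $i,j,k,l$. We define two affine varieties with
coordinates $s\in\Af^1$, $x\in\Af^{p+1}$, $y\in\Af^{q+1}$:
\begin{equation}\label{charts}
\begin{array}{llll}
U_0:&s\neq1,&N(x)=s(1-s)^i,&N(y)=(1-s)^j,\\[2pt]
U_1:&s\neq0,&N(x)=s^k,&N(y)=s^l(1-s).
\end{array}
\end{equation}
Suppose that $\Phi$ is an isomorphism from the open set $s\neq0$ of $U_0$
to the open set $s\neq1$ of $U_1$, and that $\Phi$ preserves $s$. The real
points of either variety over $s=1/2$ form a product of two round spheres.
Scaling their radii to 1, we obtain from $\Phi$ a diffeomorphism $f$ of
$S^p\times S^q$.

\begin{lem}
$X=U_0\cup_\Phi U_1$ is an irreducible good complexification of $M_f$.
\end{lem}

\begin{proof}
The inverse images of $\Af^1\setminus\{1\}$ and $\Af^1\setminus\{0\}$
under $s:X\to\Af^1$ are $U_0$ and $U_1$. Thus $s$ is an affine morphism of
finite type, and $X$ is affine.

On $U_0$ we have $y\neq0$. If $x=0$, then $s=0$, and the derivative of
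$s(1-s)^i$ at this point is 1. So the Jacobian matrix of the two equations
has rank 2 everywhere and $U_0$ is smooth. The same argument applies to
$U_1$.

Cover $X(\C)$ by the open sets $E_0=\{\re s<2/3\}$ and
$E_1=\{\re s>1/3\}$. On $E_0$ the function $1-s$ has a holomorphic square
root which is positive for real $s$. Put $\xi=(1-s)^{-i/2}x$ and
$\eta=(1-s)^{-j/2}y$. Then $s=N(\xi)$, and we get a diffeomorphism
\begin{equation}\label{half}
E_0\cong\{\xi\in\C^{p+1}\ |\ \re N(\xi)<2/3\}\times Q^q
\end{equation}
which commutes with complex conjugation. Here $Q^q$ is the complex quadric
$N(\eta)=1$, and its real part $S^q$ is a deformation retract of it. The
first factor in (\ref{half}) is star-shaped about the origin, and its real
part is a ball. Hence $E_0\cap X(\R)\subset E_0$ is a homotopy equivalence.
Using $\sqrt s$ we prove the same for $E_1$. On $E_0\cap E_1$ both square
roots exist, and they give a diffeomorphism
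$$E_0\cap E_1\cong\{s\in\C\ |\ 1/3<\re s<2/3\}\times Q^p\times Q^q$$
which commutes with conjugation. This set is also homotopy equivalent to
its real part. By the gluing theorem for open covers,
$X(\R)\subset X(\C)$ is a weak equivalence. It is a homotopy equivalence
because both spaces are manifolds.

Equations (\ref{charts}) show that $0\leq s\leq1$ on $X(\R)$. By
(\ref{half}), the part of $X(\R)$ where $s\leq1/2$ is
$D^{p+1}\times S^q$. Similarly the part where $s\geq1/2$ is
$S^p\times D^{q+1}$. They are glued by $f$, so $X(\R)\cong M_f$. Finally,
$X(\C)$ is smooth and connected, and therefore $X$ is irreducible.
\end{proof}

\subsection{Manifolds of dimensions 7 and 15}

An element of $W$ need not preserve the norms of $x$ and $y$, and we
cannot correct this by scaling, since $\sqrt s$ and $\sqrt{1-s}$ are not
rational functions. The exponents in (\ref{charts}) are there to absorb
the change of norms.

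\begin{thm}
If a diffeomorphism $f$ of $S^m\times S^m$ is the restriction of an element
$\Phi\in W$, then $M_f$ has a good complexification which is rational over
$\R$.
\end{thm}

\begin{proof}
Let $L$ be the matrix of $\Phi$. Take $p=q=m$ and
$$\binom ij=L^{-1}\binom01,\qquad\binom kl=L\binom10 .$$
In the pair $(N(x),N(y))$ on $U_0$, the exponents of $s$ are $(1,0)$ and
those of $1-s$ are $(i,j)$. By (\ref{norms}), $\Phi$ changes them to
$(k,l)$ and $(0,1)$, which are the exponents on $U_1$. So
$(s,x,y)\mapsto(s,\Phi(x,y))$ is an isomorphism between the parts of $U_0$
and $U_1$ where $s\neq0,1$. Since $\Phi$ respects positive scalars, the
induced diffeomorphism of $S^m\times S^m$ is $f$. Lemma 3 gives a good
complexification $X$ of $M_f$.

It remains to show that $U_0$ is rational. Multiplying $x$ and $y$ by
powers of $1-s$, we can reduce $i$ and $j$ modulo 2. The vector $(i,j)$ is
primitive, so three cases occur.

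\noindent 1) If $(i,j)=(0,1)$, then $U_0$ is an open subset of the quadric
$N(x)+N(y)=1$.

\noindent 2) If $(i,j)=(1,1)$, the substitution $x\mapsto y^{-1}x$ leads to
the first case.

\noindent 3) If $(i,j)=(1,0)$, then $U_0$ is an open subset of the product
of the quadrics $N(x)+(s-\frac12)^2=\frac14$ and $N(y)=1$.

All these quadrics are rational by stereographic projection.
\end{proof}

Recall that $\Theta_{15}/bP_{16}\cong\Z_2$ \cite{KM}, and fix a sphere
$\Sigma'\in\Theta_{15}\setminus bP_{16}$.

\begin{thm}
The following manifolds have a rational model containing a good
complexification as an open subset:

{\rm(a)} every closed 2-connected 7-manifold with cyclic $H_3$, in
particular every homotopy 7-sphere;

{\rm(b)} every element of $bP_{16}$;

{\rm(c)} at least one of $M$ and $M\#\Sigma'$, for every closed
6-connected 15-manifold $M$ with cyclic $H_7$.
\end{thm}

\begin{proof}
Let $m=3$ or $7$, and let $M$ be a closed $(m-1)$-connected
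$(2m+1)$-manifold with cyclic $H_m$. By Smale's theorem \cite{Smale}, a
closed simply connected manifold of dimension at least 6 has a handle
decomposition with the least numbers of handles allowed by its homology.
Adding a cancelling pair if $H_m=0$, we get a decomposition of $M$ with
four handles, of indices $0,m,m+1,2m+1$. The union of the first two is a
$D^{m+1}$-bundle over $S^m$. It is trivial, because
$\pi_2(SO(4))=\pi_6(SO(8))=0$. Turning the decomposition upside down, we
see the same for the union of the last two. Hence $M\cong M_f$ for some
diffeomorphism $f$ of $S^m\times S^m$.

In case (a), Lemma 1(a) lets us take $f\in W$. In case (b) we have
$\Sigma\cong M_{\iota(\Sigma)}$ by (\ref{sum}), and Lemma 1(b) gives the
same conclusion. In case (c), Lemma 1(b) shows that one of the classes
$f$ and $\iota(\Sigma')f$ contains an element of $W$, and
$M_{\iota(\Sigma')f}\cong M\#\Sigma'$. Now apply Theorem 1 and Lemma 2.
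\end{proof}

\noindent\underline{Remark:} For homotopy spheres the varieties are very
explicit. Take the open subsets $N(y)\neq0$ and $N(x)\neq0$ of the quadric
$N(x)+N(y)=1$ in $\K\times\K$, and reglue them along their intersection by
$C^r$, where $C=B^{-1}A^{-1}BA$. As $r$ varies, the real locus runs through
$\Theta_7$ for the quaternions and through $bP_{16}$ for the octonions.
Each of these varieties is locally isomorphic to the standard sphere in
the Zariski topology.

\subsection{Kervaire spheres}

The Kervaire sphere of dimension $4r+1$, $r\geq1$, is the boundary of the
plumbing of two copies of the tangent disc bundle of $S^{2r+1}$. By a
theorem of Browder \cite{Browder} it is exotic whenever $r+1$ is not a
power of 2. It has an action of cohomogeneity one, so the point of the
next statement is rationality.

\begin{thm}
Every Kervaire sphere has a rational model containing a good
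complexification as an open subset.
\end{thm}

\begin{proof}
For $x\in\Af^{2r+1}$ with $N(x)\neq0$ let
$R_xy=y-2\langle x,y\rangle x/N(x)$. The map $x\mapsto R_x$ from $S^{2r}$
to $O(2r+1)$ is a clutching function of the tangent bundle of $S^{2r+1}$,
since it is the derivative of the transition between the two stereographic
charts. Take $p=q=2r$ and $(i,j,k,l)=(0,1,1,0)$ in (\ref{charts}). Then
$U_0$ and $U_1$ are open subsets of the rational quadric $N(x)+N(y)=1$.
Reflections preserve $N$, so we may take for $\Phi$ the map
$(x,y)\mapsto(x,R_xy)$ followed by $(x,y)\mapsto(R_yx,y)$. By
(\ref{plumb}), the corresponding $M_f$ is the Kervaire sphere. The theorem
follows from Lemmas 3 and 2.
\end{proof}

\section{Exotic spheres of dimensions 8, 10 and 16}

An exotic sphere of even dimension at least 6 bounds no parallelizable
manifold \cite{KM}. In this part we find rational models for some of these
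spheres. We recall their description as boundaries of plumbings, write the
clutching functions in a convenient form, and then glue over a base of
higher dimension. The varieties obtained here are not claimed to contain
good complexifications.

\subsection{Examples of Frank}

Let $k\geq1$ and $p=d+k-1$, and regard $S^p$ as the unit sphere of
$\K\times\R^k$. Define $\lambda:S^{d-1}\to SO(p+1)$ by
$\lambda(y)(x,t)=(yx,t)$. A smooth map $\omega:S^p\to\K\setminus0$ gives a
map $\rho\omega:S^p\to SO(d)$, where $\rho$ is conjugation as before, and
we put
$$\Sigma(\omega)=\partial P(\rho\omega,\lambda).$$
Conjugation fixes $1\in\K$, and $\lambda$ fixes $\R^k$. Thus
$\Sigma(\omega)$ is a value of Milnor's plumbing pairing \cite{Milnor}. It
is a homotopy sphere of dimension $p+d$ and depends only on the class of
$\omega$ in $\pi_p(S^{d-1})$. We use the following result of Frank
\cite{Frank}. He detects these spheres in the cokernel of $J$ by Toda
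brackets of the form $\langle J\lambda,J\rho,\omega\rangle$.

\medskip
\noindent{\bf Theorem:} {\it If $\omega$ generates $\pi_4(S^3)$,
$\pi_6(S^3)$ or $\pi_8(S^7)$, then $\Sigma(\omega)$ is, respectively, the
nonzero element of $\Theta_8\cong\Z_2$, an element of order 3 in
$\Theta_{10}\cong\Z_6$, or the nonzero element of
$\Theta_{16}\cong\Z_2$.}
\medskip

Descriptions of the first two spheres by means of quaternions were given
by Speran\c ca \cite{Speranca}.

\begin{dfn}
A class in $\pi_p(S^{d-1})$ is admissible if it is represented by a
nowhere zero map $S^p\to\K$ of the form
$$\omega(x,t)=g_0(t)+x\,g_1(t)\,\bar x,$$
where $g_0:D^k\to\R$ and $g_1:D^k\to\mathrm{Im}\,\K$ are continuous.
\end{dfn}

\begin{lem}
The groups $\pi_4(S^3)$, $\pi_6(S^3)$ and $\pi_8(S^7)$ have admissible
generators.
\end{lem}

\begin{proof}
Let $e\in\K$ be an imaginary unit. The map $h(x)=xe\bar x$ from $S^{d-1}$
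to $S^{d-2}$ is the image of the generator $\rho$ under
$\pi_{d-1}(SO(d-1))\to\pi_{d-1}(S^{d-2})$. This homomorphism is onto,
because $\pi_2(SO(2))=\pi_6(SO(6))=0$. So $h$ is a generator. The map
$t+xe\bar x$ is homotopic to the suspension of $h$, and hence generates
$\pi_d(S^{d-1})$. This settles the first and the third group.

For the second, take $k=3$ and a map $g=g_0+g_1:(D^3,S^2)\to(S^3,1)$ of
degree one. Write $S^6$ as a quotient of $S^3\times D^3$ by putting
$x=\sqrt{1-|t|^2}\,a$ with $a\in S^3$. Then
$\omega=g_0+(1-|t|^2)ag_1a^{-1}$. Deforming the factor $1-|t|^2$ linearly
to 1 gives a homotopy without zeros from $\omega$ to $ag(t)a^{-1}$. The map
$g(t)^{-1}$ factors through $D^3$, so $\omega$ is homotopic to
$ag(t)a^{-1}g(t)^{-1}$. This is a map $S^6\to S^3\wedge S^3$ of degree
$\pm1$ followed by the commutator, and the commutator generates
$\pi_6(S^3)$ \cite{James}.
\end{proof}

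\subsection{Construction of the models}

\begin{thm}
If the class of $\omega$ is admissible, then $\Sigma(\omega)$ has a
rational model.
\end{thm}

\begin{proof}
By the Weierstrass theorem we can assume that $g_0$ and $g_1$ are
polynomials. On the affine space with coordinates $s\in\Af^1$, $t\in\Af^k$
consider the functions
$$u=1-s-N(t),\qquad v=g_0(t)^2+s^2N(g_1(t)).$$
Since $xg_1\bar x$ is imaginary, we have $N(\omega(x,t))=v$ when $s=N(x)$.
Define two affine varieties with coordinates $s,t$ and $x,y\in\K$:
$$
\begin{array}{llll}
V_0:&u\neq0,&N(x)=su,&N(y)=u,\\[2pt]
V_1:&v\neq0,&N(x)=s,&N(y)=u.
\end{array}
$$
The variety $V_1$ is an open subset of the quadric $N(x)+N(y)+N(t)=1$. So
is $V_0$, after the substitution $x\mapsto y^{-1}x$. Both are therefore
smooth and rational.

On $V_0$ put $w=ug_0(t)+xg_1(t)\bar x$. Then
$$N(w)=u^2g_0^2+(su)^2N(g_1)=u^2v,$$
so $w$ is invertible where $uv\neq0$. On this open set define a map which
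preserves $s$ and $t$ by
$$\Phi(x,y)=(z^{-1}x,\,z),\qquad z=wyw^{-1}.$$
We have $N(z)=u$ and $N(z^{-1}x)=s$, so $\Phi$ takes values in $V_1$. It is
an isomorphism onto the open set $uv\neq0$ of $V_1$: from a point $(x',z)$
we recover $x=zx'$, then $w$, and then $y=w^{-1}zw$. Let
$X=V_0\cup_\Phi V_1$. The map $(s,t)$ is an affine morphism of finite type
from $X$ to the complement of $\{u=v=0\}$ in $\Af^{k+1}$. Hence $X$ is
quasi-affine, and it is smooth and rational.

We now identify $X(\R)$. The function $u$ is nonnegative on it, and the
points with $u>0$ are those of $V_0(\R)$. The coordinates $\xi=x/\sqrt u$
and $\eta=y/\sqrt u$ give a diffeomorphism
$$V_0(\R)\cong\{(\xi,t)\ |\ |\xi|^2+|t|^2<1\}\times S^{d-1},\qquad
u=1-|\xi|^2-|t|^2 .$$
The set $V_1(\R)$ is the open subset $v\neq0$ of the sphere $S^{p+d}$, and
$u=|y|^2$ on it. It contains the sphere $y=0$, because $\omega$ has no
zeros on $S^p$. By compactness it contains the whole subset
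$|y|^2\leq2\varepsilon$ of $S^{p+d}$ for some $0<\varepsilon<1/2$. Thus
$X(\R)$ is the union of
$$\{u\geq\varepsilon\}\cong D^{p+1}\times S^{d-1}\quad\mbox{and}\quad
\{u\leq\varepsilon\}\cong S^p\times D^d,$$
where we use the coordinates of $V_0$ on the first piece and those of $V_1$
on the second.

On the common boundary $w=\varepsilon\,\omega(\xi,t)$, and
$z=\sqrt\varepsilon\,\zeta$ with $\zeta=\rho(\omega(\xi,t))\eta$. Hence
$z^{-1}x=\zeta^{-1}\xi$, and the gluing map is
$$\big((\xi,t),\eta\big)\longmapsto\big((\zeta^{-1}\xi,t),\zeta\big).$$
Here $(\xi,t)$ lies on the sphere of radius $r=\sqrt{1-\varepsilon}$. After
scaling this radius to 1 the gluing map becomes
$A_\lambda^{-1}B_{\rho\omega_r}$, where $\omega_r(\xi,t)=\omega(r\xi,rt)$.
By the choice of $\varepsilon$, the map $\omega_c$ has no zeros on $S^p$
for $r\leq c\leq1$, so $\omega_r$ is homotopic to $\omega$. Formula
(\ref{plumb}) gives $X(\R)\cong\Sigma(\omega)$, and Lemma 2 completes the
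proof.
\end{proof}

The two elements of order 3 in $\Theta_{10}$ differ only by orientation,
and a standard sphere is the real locus of a rational quadric. So Theorems
2 and 4, Lemma 4 and the theorem of Frank give

\begin{cor}
Every homotopy sphere of dimension 7, 8 or 16 has a rational model. So does
every homotopy 10-sphere of odd order, and every homotopy 15-sphere that
bounds a parallelizable manifold.
\end{cor}

\noindent\underline{Remark:} All the homotopy spheres realized in Theorems
3 and 4 and in Corollary 1 bound spin manifolds. I do not know whether a
homotopy sphere which bounds no spin manifold can have a rational model or
a good complexification. The first such spheres occur in dimensions 9 and
10.

\end{document}
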